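\documentclass{amsart}
\usepackage{amssymb}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\A{\mathcal A}
\newcommand\M{\mathcal M}
\newcommand\X{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\h{\mathfrak h}
\newcommand\Mt{\widetilde M}
\newcommand\Ut{\widetilde U}
\newcommand\St{\widetilde S}
\newcommand\et{\tilde e}
\DeclareMathOperator\Griff{Griff}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\AJ{AJ}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Integral Structure of Abel--Jacobi Images]{The Johnson
Homomorphism and the Integral Structure of Abel--Jacobi Images}
\author{Claude}
\date{Autonomous unpublished manuscript}

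\maketitle

\section{Introduction}

The Griffiths group $\Griff_d(A)$ of a complex abelian variety $A$ is the
group of homologically trivial $d$-cycles on $A$ modulo algebraic
equivalence. When $A$ is a very general jacobian, or a very general
principally polarized abelian variety, the Abel--Jacobi map takes this group
to the quotient of an intermediate jacobian by a copy of $A$. Denote the
image by $I_d(A)$. Hain \cite{hain} and Nori \cite{nori} classified normal
functions over the corresponding moduli spaces, but only up to torsion. Hain
found that, in the case of $1$-cycles, each normal function over the moduli
space of curves with a level structure is, modulo torsion, a multiple of
$e/2$. Here $e$ is the normal function of Ceresa's cycle $C-C^-$
\cite{ceresa}, whose monodromy is twice the Johnson homomorphism. He left
open whether $e/2$ itself occurs.

In this paper we study these groups over $\Z$. The main result (Theorem
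\ref{free}) concerns an arbitrary family of principally polarized abelian
varieties that has Zariski dense monodromy and a degeneration of toric rank
at least $3$. It says that, for the very general member $A$,
$$
I_d(A)\approx(\text{a finite group})\oplus(\text{a free abelian group}).
$$
For very general jacobians and very general principally polarized abelian
varieties the finite group is trivial, so that $I_d(A)$ is \emph{free}. This
is a statement about all cycles on $A$, whatever covering of the moduli space
is needed to define them.

Combining this with the Johnson homomorphism, we show in Section
\ref{ceresa} that for a very general curve of genus $g\ge3$ there is a
homomorphism
$$
\Griff_1(\Jac C)\to\Z,\qquad C-C^-\mapsto 1 .
$$
The same holds for the cycles $W_d-W_d^-$ with $1\le d\le g-2$. In
particular, Ceresa's cycle spans a direct summand of the Griffiths group and
is divisible by no prime. This settles the status of $e/2$. It exists as a
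normal function at every even level, but it is not the normal function of a
cycle on the jacobian, even after base change. The normal functions over a
level covering of $\M_g$ that come from such cycles are exactly the integer
multiples of $e$.

There are two further applications. In Section \ref{kummer} we show that the
integral Hodge conjecture fails for $d$-cycles, $1\le d\le g-2$, on the
Kummer manifold of a very general jacobian. When $g=3$ this is a simply
connected threefold of Kodaira dimension zero. In Section \ref{abelian} we
remove the words ``up to torsion'' from Nori's theorem: on a very general
principally polarized abelian variety of dimension at least $4$, the
Abel--Jacobi map vanishes on the Griffiths group. For a very general abelian
threefold, on the other hand, we find a free direct summand of infinite rank.

The closest earlier work is that of Schoen \cite{schoen}, Rosenschon and
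Srinivas \cite{rs}, and Totaro \cite{totaro}. It culminates in Totaro's
theorem that the Chow group of a very general principally polarized abelian
threefold is infinite modulo every prime. These authors control torsion
cycles of codimension $2$ by the $p$-adic method of Bloch and Esnault
\cite{be}. We borrow their idea that a $p$th part of a Galois invariant cycle
is Galois invariant once the torsion is under control. What is needed here,
however, is control of all cycles whose \emph{invariant} is torsion. We get
it from an elementary inequality (\ref{estimate}), which bounds the periods
of a cycle in terms of its degree. It is of the isoperimetric type introduced
by Federer and Fleming \cite{ff}, and it may be viewed as a metric
counterpart of Zharkov's tropical treatment of $C-C^-$ \cite{zharkov}.

The method also yields a short proof of a known result, the theorem of Engel,
de~Gaay Fortman and Schreieder \cite{egs} that odd multiples of the minimal
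classes are not algebraic on very general abelian varieties of dimension
$\ge4$. We include it because it shows that the factor of $2$ in their
theorem is the factor of $2$ in Hain's.

We do not determine the Griffiths groups themselves. Nothing is proved about
the kernel of the Abel--Jacobi map, nor do we compute the rank of
$I_d(\Jac C)$ when $g\ge4$.

\section{Cycles and Normal Functions}

Throughout, $g\ge3$, $1\le d\le g-2$ and $n=2d+1$. The group of $2g\times2g$
symplectic matrices is denoted by $Sp_g$, and its fundamental representations
by $V(\lambda_j)$.

Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$.
Set $H=H_1(A,\Z)$ and $H^*=H^1(A,\Z)$. Both carry unimodular symplectic
forms. With the Pontrjagin product, $H_\bullet(A,\Z)=\Lambda^\bullet H$. We
identify cohomology classes with translation invariant forms. If $a_i,b_i$ is
a symplectic basis of $H$, set
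$$
\omega=\sum a_i\wedge b_i,\qquad \omega_d=\omega^d/d!\in\Lambda^{2d}H .
$$
The \emph{minimal class} $\omega_d$ is Poincar\'e dual to
$\theta^{g-d}/(g-d)!$. Define
$$
Q_d=\Lambda^nH/(H\wedge\omega_d),\qquad J_d=Q_d\otimes\R/\Z .
$$
The group $Q_d$ is torsion free (see (\ref{span})), and its dual $Q_d^*$ is
the annihilator of $H\wedge\omega_d$ in $\Lambda^nH^*$. The representation
$Q_d\otimes\Q$ is the sum of one copy of each $V(\lambda_j)$ with $j$ odd and
$3\le j\le\min(n,2g-n)$.

A homologically trivial $d$-cycle $Z$ in $A$ is the boundary of an integral
current $\Gamma$. Integrating invariant forms over $\Gamma$ gives
$$
\AJ(Z)\in\Lambda^nH\otimes\R/\Z .
$$
This is Griffiths' Abel--Jacobi invariant, with the intermediate jacobian
regarded as a real torus. Denote its image in $J_d$ by $\nu(Z)$, and the
group of all $\nu(Z)$ by $I_d(A)$. Write $Z^-$ for the image of $Z$ under
$-1$. Then $\nu(Z^-)=-\nu(Z)$.

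Now consider an algebraic family of principally polarized abelian varieties
$A_m$ over a smooth connected variety $M$. Denote the universal covering of
$M$ by $\Mt$. Over $\Mt$ we identify all of the lattices $H$, and thus all of
the tori $J_d$.

\begin{definition}
Let $S$ be a connected finite \'etale covering of a non-empty Zariski open
subset $U$ of $M$. Let $\cZ$ be a family of homologically trivial $d$-cycles
$Z_s\subset A_s$, $s\in S$, whose components are flat over $S$. We call
$s\mapsto\nu(Z_s)$ an \emph{algebraic normal function over $M$}.
\end{definition}

Such a function is holomorphic. It is a normal function in the sense of
\cite[\S6]{hain}; that is, it is admissible. We will often use the following
observation. The inverse image $\Ut$ of $U$ in $\Mt$ is connected and dense,
and each component $\St$ of $S\times_U\Ut$ maps onto both $\Ut$ and $S$. On
$\St$, an algebraic normal function is simply a continuous map to the fixed
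torus $J_d$.

\begin{lemma}\label{spread}
Suppose that the family is defined over a countable algebraically closed
field $k\subset\C$ and that its monodromy is Zariski dense in $Sp_g$. For $m$
outside a countable union of proper subvarieties of $M$:
\begin{enumerate}
\item[(a)] $\nu$ factors through $\Griff_d(A_m)$;
\item[(b)] any finitely many elements of $I_d(A_m)$ are the values, at a
point $s$ above $m$, of algebraic normal functions defined over $k$ on one
covering $S$;
\item[(c)] an algebraic normal function defined over $k$ that vanishes at a
point above $m$ vanishes identically.
\end{enumerate}
In particular, $I_d(A_m)$ is countable.
\end{lemma}

\begin{proof}
The invariants of algebraically trivial cycles lie in the subtorus attached
to a Hodge substructure of level at most $1$. The very general fiber has
Mumford--Tate group $GSp_g$, so each $V(\lambda_j)$ is an irreducible Hodge
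structure of level $j$. This gives (a).

Take $m$ to be generic over $k$, so that it imbeds $k(M)$ in $\C$. Each
component of a Chow variety of $A_m$ has a point over the algebraic closure
of $k(M)$ in $\C$. Every cycle is therefore algebraically equivalent to one
defined over a finite extension of $k(M)$. Spreading out gives (b).

There are only countably many pairs $(S,\cZ)$ over $k$, and the zero locus of
an admissible normal function is algebraic \cite{bp}. Removing the images of
those zero loci that are proper gives (c).
\end{proof}

\section{An Estimate for Harmonic Volume}

Give $A$ the flat metric whose K\"ahler form is $\theta$. For a cycle
$Z=\sum n_iZ_i$, set
$$
\deg Z=\sum|n_i|\int_{Z_i}\theta^d/d! .
$$
By Wirtinger's theorem, this is the mass of $Z$. For an $n$-tuple
$\xi=(\xi_1,\dots,\xi_n)$ of elements of $H^*$, set
$$
[\xi]=\xi_1\wedge\dots\wedge\xi_n,\qquad
h_A(\xi)=\sum_{j=1}^n\ \prod_{i\ne j}\|\xi_i\| ,
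$$
where $\|\xi_i\|$ is the length of $\xi_i$ as an invariant $1$-form. Up to a
universal constant, this is its Hodge norm. For $t\in\R/\Z$, write $|t|$ for
the distance from $t$ to $0$. The periods $\langle\AJ(Z),[\xi]\rangle$ are
volumes in a real torus, as in the work of Harris \cite{harris}, and they can
be bounded as such.

\begin{proposition}\label{estimate}
For every homologically trivial $d$-cycle $Z$ in $A$ and every $\xi$,
$$
\bigl|\langle\AJ(Z),[\xi]\rangle\bigr|\le h_A(\xi)\,\deg Z .
$$
\end{proposition}

\begin{proof}
The $\xi_i$ define a homomorphism $f:A\to T=\R^n/\Z^n$ with $f^*dx_i=\xi_i$.
Write $Z=\partial\Gamma$. Then $f_*\Gamma$ is an integral current of top
dimension on $T$, so it is given by an integer valued function $u\in L^1(T)$.
The mean of this function is
$$
\bar u=\int_Tu\,dx=\int_\Gamma[\xi].
$$
If $\psi$ is a smooth function on $T$, then by Stokes' theorem
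$$
\int_Tu\,\partial_j\psi\,dx=\pm\int_Z(f^*\psi)\,
\xi_1\wedge\dots\wedge\widehat{\xi_j}\wedge\dots\wedge\xi_n .
$$
So the distribution $\partial_ju$ is a measure of total variation at most
$\deg Z\prod_{i\ne j}\|\xi_i\|$. Translating in one coordinate at a time, we
find that
$$
\int_T|u(x+y)-u(x)|\,dx\le h_A(\xi)\deg Z
$$
for all $y\in[0,1]^n$. Averaging over $y$ gives
$\int_T|u-\bar u|\,dx\le h_A(\xi)\deg Z$. Since $u$ takes integer values, the
integrand is everywhere at least the distance from $\bar u$ to $\Z$.
\end{proof}

The point is that the degree is bounded in a family of cycles, however badly
the covering $S$ is ramified at infinity.

Return to a family over $M$. For $x\in\Mt$, write $h_x$ for $h_{A_x}$.

\begin{definition}
A continuous map $f:\Mt\to J_d$ has \emph{finite degree} if there is a
constant $D$ such that
$$
|\langle f(x),[\xi]\rangle|\le D\,h_x(\xi)
$$
for all $x\in\Mt$ and all $\xi$ with $[\xi]\in Q_d^*$.
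\end{definition}

The maps of finite degree form a group.

\begin{corollary}\label{findeg}
If the pullback to $\St$ of a continuous map $f:\Mt\to J_d$ is an algebraic
normal function, then $f$ has finite degree.
\end{corollary}

\begin{proof}
By flatness, $\deg Z_s$ is bounded. The inequality therefore holds on $\Ut$
by (\ref{estimate}), and on $\Mt$ by continuity.
\end{proof}

\section{Collapsing Classes}

Call $\xi$ \emph{collapsing} if $[\xi]\in Q_d^*$ and
$\inf_{x\in\Mt}h_x(\xi)=0$. Let $P\subseteq Q_d^*$ be the subgroup generated
by the $[\xi]$ with $\xi$ collapsing. The following is immediate from the
definitions.

\begin{lemma}\label{const}
A constant map $\Mt\to J_d$ of finite degree is annihilated by $P$. \qed
\end{lemma}

Our next task is to show that $P$ is large. Given a symplectic basis
$\alpha_i,\beta_i$ of $H^*$, set $\theta_i=\alpha_i\wedge\beta_i$ and
$\theta_I=\bigwedge_{i\in I}\theta_i$. Put
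$$
\phi_0=\alpha_1\wedge\alpha_2\wedge\alpha_3\wedge\theta_{\{4,\dots,d+2\}} .
$$

\begin{lemma}\label{span}
The subgroup $H\wedge\omega_d$ is a direct summand of $\Lambda^nH$. Its
annihilator $Q_d^*$ is generated by the $Sp_g(\Z)$-orbit of $\phi_0$.
\end{lemma}

\begin{proof}
Say that a factor of a monomial in the $\alpha_i,\beta_i$ is \emph{unpaired}
if the other basis element with the same index does not occur. A monomial of
degree $n$ has an odd number of unpaired factors. If it has three or more, it
vanishes on $H\wedge\omega_d$. Otherwise it is $\pm\eta\wedge\theta_I$, where
$\eta\in\{\alpha_i,\beta_i\}$, $i\notin I$ and $|I|=d$, and
$$
\langle x\wedge\omega_d,\eta\wedge\theta_I\rangle=\eta(x).
$$
It follows that $H\wedge\omega_d$ is a summand. It also follows that $Q_d^*$
is generated by the monomials with at least three unpaired factors, together
with the elements
\begin{equation}\label{diff}
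\eta\wedge\theta_K\wedge(\theta_j-\theta_k),
\end{equation}
where $i,j,k$ are distinct and not in $K$.

Let $R\subseteq Q_d^*$ be the span of the orbit of $\phi_0$. It contains
every monomial, in every symplectic basis, with exactly three unpaired
factors. Suppose that it contains all those with $u\ge3$ unpaired factors.
After some substitutions $(\alpha_l,\beta_l)\mapsto(\beta_l,-\alpha_l)$, a
monomial with $u+2$ unpaired factors has the form
$\psi\wedge\alpha_j\wedge\beta_k$, where $j\ne k$ and $\psi$ involves neither
index. We have
$$
\psi\wedge\alpha_j\wedge\beta_k
=\psi\wedge\alpha_j\wedge(\beta_j+\beta_k)-\psi\wedge\theta_j .
$$
The pairs $(\alpha_j,\beta_j+\beta_k)$ and $(\alpha_k-\alpha_j,\beta_k)$ can
replace the $j$th and $k$th pairs of the basis. So both terms on the right
are monomials with $u$ unpaired factors. By induction, $R$ contains all
monomials with at least three unpaired factors.

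Finally,
$$
\theta_j-\theta_k=(\alpha_j+\alpha_k)\wedge(\beta_j-\beta_k)
+\alpha_j\wedge\beta_k-\alpha_k\wedge\beta_j .
$$
The pairs $(\alpha_j,\beta_j-\beta_k)$ and $(\alpha_j+\alpha_k,\beta_k)$ can
also replace the $j$th and $k$th pairs. So (\ref{diff}) is a signed sum of
three monomials with three unpaired factors each, and lies in $R$.
\end{proof}

By a \emph{degeneration of toric rank $\rho$} we mean a holomorphic map from
the punctured disk to $M$ whose monodromy $T$ on $H^*$ is unipotent, with
$T-1$ of rank $\rho$. Denote by $\M_g(l)$ and $\A_g(l)$ the moduli spaces of
curves and of principally polarized abelian varieties with a level $l\ge3$
structure. Their universal coverings are Teichm\"uller space $\X_g$ and
Siegel space $\h_g$.

\begin{proposition}\label{index}
Suppose that the family has Zariski dense monodromy and a degeneration of
toric rank $\rho\ge3$. Then the index $r=[Q_d^*:P]$ is finite. It equals $1$
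if the monodromy group is $Sp_g(\Z)$. It also equals $1$ for the universal
jacobian over $\M_g(l)$ and the universal abelian variety over $\A_g(l)$.
\end{proposition}

\begin{proof}
The monodromy weight filtration of the degeneration has $W_0$ equal to the
image of $T-1$, which is isotropic, and $W_1=W_0^\perp$. Choose a symplectic
basis of $H^*$ such that $\alpha_1,\dots,\alpha_\rho$ span $W_0$ over $\Q$.
Approach the puncture along a radius, lifted to $\Mt$, and let $y$ be minus
the logarithm of the distance to the puncture. By Schmid's estimates
\cite[(6.6)]{schmid}, an element of $W_k$ has Hodge norm $O(y^{(k-1)/2})$.
Thus
$$
\|\alpha_i\|=O(y^{-1/2}),\qquad\|\beta_i\|=O(y^{1/2})\qquad(i\le\rho),
$$
and the other basis elements have bounded norm.

Let $\xi$ be the list of factors of $\phi_0$. The exponents of $y$ in the
bounds for these factors add up to $-3/2$, and each is at least $-1/2$. So
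$h_x(\xi)=O(y^{-1})$, and $\phi_0\in P$.

The group $P$ is preserved by every element of $Sp_g(\Z)$ that preserves the
image of $\Mt$ in $\h_g$. In particular it is preserved by the monodromy
group. Hence $P\otimes\Q$ is an $Sp_g$-submodule containing $\phi_0$, and $r$
is finite by (\ref{span}). In the three cases listed, $P$ is preserved by all
of $Sp_g(\Z)$. For $\M_g(l)$ this is because the mapping class group
$\Gamma_g$ acts on $\X_g$ and maps onto $Sp_g(\Z)$. In these cases
(\ref{span}) gives $P=Q_d^*$.
\end{proof}

\section{The Structure of the Abel--Jacobi Image}

In this section the family satisfies the hypotheses of (\ref{index}), and $r$
is the index defined there. The annihilator $P^\perp$ of $P$ in $J_d$ is a
group of order $r$.

\begin{proposition}\label{torsion}
An algebraic normal function of finite order takes its values in $P^\perp$.
In particular, it is killed by $r$.
\end{proposition}

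\begin{proof}
On the connected space $\St$ it is a continuous map to a finite subgroup of
$J_d$, and so is constant. By (\ref{findeg}) this constant has finite degree.
Now apply (\ref{const}).
\end{proof}

\begin{theorem}\label{free}
Let $A$ be the very general member of a family of principally polarized
abelian varieties that has Zariski dense monodromy and a degeneration of
toric rank at least $3$. Then $I_d(A)$ is the direct sum of a finite group of
order dividing $r$ and a free abelian group. If $A$ is the jacobian of a very
general curve, or a very general principally polarized abelian variety, then
$I_d(A)$ is free, and
$$
\Griff_d(A)\approx\ker\nu\oplus I_d(A).
$$
\end{theorem}

\begin{proof}
Let $A=A_m$, with $m$ as in (\ref{spread}). All coverings and cycles in this
proof are defined over $k$. By (\ref{spread}), a linear relation between
values above $m$ holds identically. So, by (\ref{torsion}), the torsion
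subgroup of $I_d(A)$ is contained in $P^\perp$.

Pontrjagin's criterion \cite[(19.1)]{fuchs} says that a countable torsion
free abelian group is free if its subgroups of finite rank are free. It
therefore suffices to prove that every subgroup $B$ of $I_d(A)$ of finite
rank is finitely generated.

Choose algebraic normal functions $\nu_1,\dots,\nu_q$ on a covering $S$ whose
values at a point $s$ above $m$ span $B\otimes\Q$. Let $b\in B$. It is the
value, at a point above $s$, of an algebraic normal function $\mu$ on a
Galois covering $S'$ of a Zariski open subset $S^\circ$ of $S$. There is an
identity
$$
a\mu=\sum c_i\nu_i
$$
with integer coefficients and $a\ne0$. If $\sigma$ is a deck transformation
of $S'$ over $S^\circ$, then $\sigma^*\mu-\mu$ is an algebraic normal
function killed by $a$. By (\ref{torsion}) it is killed by $r$. Hence $r\mu$
descends to $S^\circ$.

The solutions $z$ of $az=r\sum c_i\nu_i$ form a finite unramified covering of
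$S$, and $r\mu$ is a section of this covering over $S^\circ$. Since
$\pi_1(S^\circ)$ maps onto $\pi_1(S)$, this section extends to $S$. So every
element of $rB$ determines a section over the one variety $S$ of the bundle
of tori $J_d$. Taking its topological class gives a homomorphism
\begin{equation}\label{class}
rB\to H^1(S,Q_d),
\end{equation}
where $Q_d$ now denotes the local system. The target is finitely generated.

Suppose that $rb$ lies in the kernel. The admissible normal function
$r\sum c_i\nu_i$ then has trivial class. It defines an extension
$$
0\to Q_d\otimes\Q\to\mathbb E\to\Q\to0
$$
of admissible variations that splits as an extension of local systems. As the
monodromy over $S$ is Zariski dense, $H^0(S,Q_d\otimes\Q)=0$. So
$H^0(S,\mathbb E)$ maps isomorphically to $\Q$. By the theorem of the fixed
part \cite{sz}, it is a constant subvariation, and so the extension splits as
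an extension of rational variations. This says that $\sum c_i\nu_i$ is
torsion. The kernel of (\ref{class}) is therefore torsion, and hence finite.
It follows that $rB$ is finitely generated. So is $B$, as its $r$-torsion is
finite.

The last assertion follows from the case $r=1$ of (\ref{index}).
\end{proof}

\section{The Cycle $C-C^-$}\label{ceresa}

Let $W_d\subset\Jac C$ be the image of the $d$th symmetric power of $C$ under
an Abel--Jacobi map. Its class is $\omega_d$. A change of base point changes
$\AJ(W_d-W_d^-)$ by an element of $(H\wedge\omega_d)\otimes\R/\Z$. So
$$
e_d=\nu(W_d-W_d^-)
$$
depends only on $C$, and defines a continuous $\Gamma_g$-equivariant map
$e_d:\X_g\to J_d$. The map $e_1$ is Hain's $e$.

Fix a hyperelliptic involution $\iota\in\Gamma_g$. Its fixed set
$\mathcal H\subset\X_g$ is connected. Taking a Weierstrass point as base
point, one sees that $e_d$ vanishes on $\mathcal H$. Let
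$\et_d:\X_g\to Q_d\otimes\R$ be the lift of $e_d$ that vanishes on
$\mathcal H$. Then
$$
c_d(\gamma)=\et_d(\gamma x)-\gamma\,\et_d(x)\in Q_d
$$
is independent of $x$ and is a crossed homomorphism on $\Gamma_g$. It
vanishes on the centralizer $\Delta$ of $\iota$, because $\Delta$ preserves
$\mathcal H$.

We have $d!\,W_d=C^{*d}$, where $*$ denotes Pontrjagin product. Also
$\AJ(Z*Y)=\AJ(Z)\wedge[Y]$ whenever $Z$ is homologically trivial. Factoring
$C-C^-$ out of $C^{*d}-(C^-)^{*d}$, we obtain
$d!\,e_d=d!\,e_1\wedge\omega_{d-1}$. Thus $\et_d=\et_1\wedge\omega_{d-1}$. On
the Torelli group $T_g$, the homomorphism $c_1$ is, up to sign, twice the
Johnson homomorphism $\tau:T_g\to Q_1$; see the proof of
\cite[(8.3)]{hain}. Consequently
\begin{equation}\label{johnson}
c_d(\gamma)=\pm2\,\tau(\gamma)\wedge\omega_{d-1}\qquad(\gamma\in T_g).
\end{equation}

When $d=1$, the next lemma is close to Morita's work \cite{morita} on the
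half integral extension of $\tau$ to the mapping class group. We give a
direct proof that works for all $d$.

\begin{lemma}\label{cocycle}
For no prime $p$ is there a $v\in Q_d$ such that
$c_d(\gamma)\equiv\gamma v-v \bmod p$ for all $\gamma\in\Gamma_g$.
\end{lemma}

\begin{proof}
Take the standard chain of $2g$ simple closed curves, each preserved by
$\iota$. The Dehn twists about them lie in $\Delta$. Denote their homology
classes by $x_1,\dots,x_{2g}$, oriented so that $x_i\cdot x_{i+1}=1$. The
span $H'$ of $x_1,\dots,x_6$ is unimodular. Write
$$
H=H'\oplus H'',\qquad \omega=\omega'+\omega'',\qquad
Q'=\Lambda^3H'/(H'\wedge\omega'),
$$
where $H''$ is the orthogonal complement of $H'$. Choose a symplectic basis
$a_i,b_i$ ($4\le i\le g$) of $H''$. In
$\Lambda^\bullet H'\otimes\Lambda^\bullet H''$, take the coefficient of the
monomial $\bigwedge_{i=4}^{d+2}a_i\wedge b_i$. This defines an
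$Sp(H')$-equivariant map
$$
\pi:Q_d\to Q'
$$
that takes $u\wedge\omega_{d-1}$ to $u$ for each $u\in\Lambda^3H'$.

The boundary of a regular neighborhood of the first three curves of the chain
is a bounding pair, whose members are interchanged by $\iota$ and have class
$\pm(x_1+x_3)$. Let $t$ be the Dehn twist about one of them, and put
$t'=\iota t\iota^{-1}$. Since $c_d(\iota)=0$ and $\iota$ acts on $Q_d$ as
$-1$, we have $c_d(t')=-c_d(t)$. So $c_d(tt'^{-1})=2c_d(t)$. By Johnson's
formula \cite{johnson}, $\tau(tt'^{-1})=\pm x_1\wedge x_2\wedge x_3$. With
(\ref{johnson}), this gives
$$
\pi c_d(t)=\pm u,\qquad\text{where }u=x_1\wedge x_2\wedge(x_1+x_3).
$$

Set $H_1=\langle x_1,x_2\rangle$ and $H_2=\langle x_4,x_5\rangle$, and let
$H_3$ be the orthogonal complement of their sum in $H'$. As a module over the
product of the $SL(H_i)$,
$$
Q'\approx(H_1\otimes H_2\otimes H_3)\oplus H_1\oplus H_2\oplus H_3 ,
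$$
where $H_2\oplus H_3$ is imbedded by $z\mapsto x_1\wedge x_2\wedge z$. As
$x_1+x_3$ is a primitive element of $H_2\oplus H_3$, the element $u$ is
non-zero modulo every prime.

Suppose that $v$ exists. Taking $\gamma=tt'^{-1}$, which acts trivially on
$Q_d$, we get $2u\equiv0\bmod p$. So $p=2$. Let $w\in Q'/2Q'$ be the image of
$\pi(v)$. Since $c_d$ vanishes on $\Delta$, the vector $w$ is fixed by the
transvections along $x_1,\dots,x_6$. The group they generate contains
$SL(H_1)\times SL(H_2)$. Hence $w=x_1\wedge x_2\wedge z$ for some
$z\in H_3/2H_3$.

The contraction $\Lambda^3H'\to H'$ takes $x\wedge\omega'$ to $2x$. So it
induces an equivariant map $Q'/2Q'\to H'/2H'$, which takes $w$ to $z$. Thus
$z$ is fixed by the six transvections. This means that it is orthogonal
mod $2$ to a basis of $H'$, so that $z=0$ and $w=0$. But then
$u\equiv tw-w=0\bmod2$, which is false.
\end{proof}

\begin{proposition}\label{indiv}
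Let $p$ be a prime. No algebraic normal function $\mu$ over $\M_g(3)$
satisfies $p\mu=e_d$.
\end{proposition}

\begin{proof}
Suppose that $p\mu=e_d$. On $\St$, the map $\mu-\et_d/p$ to $J_d$ is
continuous and killed by $p$, and so is constant. Hence $\mu$ is the pullback
of a map
$$
f=(\et_d+v)/p:\X_g\to J_d
$$
with $v\in Q_d$. By (\ref{findeg}), $f$ has finite degree. If
$\gamma\in\Gamma_g$, then $h_{\gamma x}(\gamma\xi)=h_x(\xi)$, so that
$x\mapsto\gamma f(\gamma^{-1}x)$ also has finite degree. The difference of
these two maps is the constant
$$
\bigl(c_d(\gamma)+v-\gamma v\bigr)/p\in J_d .
$$
It vanishes by (\ref{const}) and (\ref{index}). This contradicts
(\ref{cocycle}).
\end{proof}

\begin{theorem}\label{summand}
If $C$ is a very general curve of genus $g\ge3$ and $1\le d\le g-2$, there is
a homomorphism $\chi:\Griff_d(\Jac C)\to\Z$, factoring through $\nu$, such
that
$$
\chi(W_d-W_d^-)=1 .
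$$
\end{theorem}

\begin{proof}
By (\ref{spread}) and (\ref{indiv}), the element $e_d(C)$ is divisible by no
prime in $I_d(\Jac C)$. This group is free by (\ref{free}), so $e_d(C)$ spans
a direct summand.
\end{proof}

\begin{corollary}\label{odd}
Let $Z$ be a $d$-cycle on a very general jacobian whose class is
$m\omega_d$, with $m$ odd. Then $\nu(Z-Z^-)$ has infinite order. In
particular, $Z$ is not algebraically equivalent to $Z^-$.
\end{corollary}

\begin{proof}
The cycle $Y=Z-mW_d$ is homologically trivial, and
$\nu(Z-Z^-)=me_d+2\nu(Y)$. So $\chi(Z-Z^-)=m+2\chi(Y)$, which is odd.
\end{proof}

We can now complete Hain's classification. Let $L$ be a torsion free subgroup
of finite index in $Sp_g(\Z)$, and let $\M_g(L)$ be the quotient of $\X_g$ by
the inverse image $\Gamma_g(L)$ of $L$ in $\Gamma_g$.

\begin{theorem}\label{half}
Consider the normal functions with values in $J_d$ that are defined on a
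Zariski open subset of $\M_g(L)$.
\begin{enumerate}
\item[(a)] Those that become the normal function of a family of cycles on the
jacobian after a finite base change are exactly the integer multiples
of $e_d$.
\item[(b)] If $L$ is contained in the congruence subgroup of level $2$, there
is a normal function $f$ on $\M_g(L)$ with $2f=e_d$. Neither $f$, nor its sum
with a torsion section, comes from a family of cycles on the jacobian.
\end{enumerate}
\end{theorem}

\begin{proof}
The representation $Q_d\otimes\Q$ contains $V(\lambda_3)$ once. So, by
\cite[(7.1) and (8.2)]{hain}, these normal functions form a finitely
generated group of rank one. Those in (a) form a subgroup that contains
$e_d$. It is torsion free by (\ref{torsion}) and (\ref{index}), and so is
cyclic. By (\ref{indiv}), $e_d$ is a generator.

The image of $\Delta$ in $Sp_g(\Z)$ contains the congruence subgroup of level
$2$, by a theorem of A'Campo \cite{acampo}. So in (b) we have
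$\Gamma_g(L)\subseteq T_g\Delta$. It follows from (\ref{johnson}) that $c_d$
takes even values on $\Gamma_g(L)$. Hence $f=\et_d/2$ descends to a
holomorphic section over $\M_g(L)$. It is admissible because $2f$ is. The
rest follows from (a).
\end{proof}

\section{Kummer Manifolds}\label{kummer}

Let $\beta:\widetilde A\to A$ be the blow up of the $2^{2g}$ points fixed by
$-1$, and let $q:\widetilde A\to X$ be the quotient by the lifted involution.
The \emph{Kummer manifold} $X$ is smooth and projective, and has Kodaira
dimension zero. It is simply connected \cite{spanier}.

\begin{theorem}
Let $X$ be the Kummer manifold of the jacobian of a very general curve of
genus $g\ge3$. For each $d$ with $1\le d\le g-2$, there is a Hodge class in
$H_{2d}(X,\Z)$ no odd multiple of which is algebraic, even modulo torsion.
\end{theorem}

\begin{proof}
The Kummer manifolds form a smooth family over $\h_g$, so we may identify
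their homology groups. Suppose first that $A$ is a product of elliptic curves
$E_1,\dots,E_g$. For each subset $I$ of size $d$, the strict transform of
$E_I=\prod_{i\in I}E_i$ maps with degree $2$ onto a subvariety $R_I$ of $X$.
We have $\beta_*q^*[R_I]=[E_I]$. So the class $\kappa=\sum_I[R_I]$ satisfies
$$
\beta_*q^*\kappa=\omega_d .
$$
This identity persists over all of $\h_g$. The kernel of $\beta_*$ is spanned
by the classes of linear subspaces of the exceptional divisors. Therefore
$q^*\kappa$ is a Hodge class for every $A$, and so is
$\kappa=\frac12q_*q^*\kappa$.

If $Y$ is a cycle on $X$ whose class is $m\kappa$ modulo torsion, then
$Z=\beta_*q^*Y$ has class $m\omega_d$ and equals $Z^-$. When $A$ is a very
general jacobian, (\ref{odd}) forces $m$ to be even.
\end{proof}

Totaro \cite{totaro2} has proved the integral Hodge conjecture for threefolds
of Kodaira dimension zero that have a non-zero holomorphic $3$-form. Benoist
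and Ottem \cite{bo} showed that some such hypothesis is needed, using
products of an Enriques surface and an elliptic curve. The case $g=3$ of the
theorem shows that simple connectivity cannot take its place.

\section{Very General Abelian Varieties}\label{abelian}

We use the following case of a theorem of Nori \cite{nori}, in the form
recorded in \cite[(14.3)]{hain}. \emph{Suppose that $g\ge4$ and $j\ge3$, and
that $S$ is a finite unramified covering of a Zariski open subset of
$\A_g(3)$. Then the normal functions on $S$ associated to a variation of
negative weight with monodromy $V(\lambda_j)$ form a finite group.}

\begin{theorem}\label{zero}
If $A$ is a very general principally polarized abelian variety of dimension
$g\ge4$, then $I_d(A)=0$ for $1\le d\le g-2$. Equivalently, every
homologically trivial cycle on $A$ has the same Abel--Jacobi invariant as an
algebraically trivial one.
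\end{theorem}

\begin{proof}
The group $I_d(A)$ is torsion by (\ref{spread}) and Nori's theorem, and it is
free by (\ref{free}). For the second form, note that the differences of
translates of a cycle of class $\theta^{g-d}$ have invariants that fill out
$(H\wedge\omega_d)\otimes\R/\Z$. For divisors and $0$-cycles there is nothing
to prove.
\end{proof}

In dimension $3$ the group is as large as it can be. The use of isogenies in
the next proof is due to Nori \cite{nori3}. The result strengthens Totaro's
theorem \cite{totaro}, which follows by reduction mod $p$.

\begin{theorem}
If $A$ is a very general principally polarized abelian threefold, then
$I_1(A)$ is a free abelian group of infinite rank, and is a direct summand of
$\Griff_1(A)$.
\end{theorem}

\begin{proof}
By (\ref{free}), only the rank is in question. Suppose that it is finite. The
proof of (\ref{free}), with $r=1$, then shows that all algebraic normal
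functions defined over $\overline\Q$ descend to a single unramified covering
of a single Zariski open subset $U$ of $\A_3(3)$. Regarded as multivalued
functions on $\h_3$, they are then all unramified over $\Ut$.

The period map $\X_3\to\h_3$ is ramified along the hyperelliptic locus, where
its two local sheets are interchanged by a hyperelliptic involution. So $e_1$
is a two valued function on a dense open subset of $\h_3$, and it changes
sign around the divisor $\mathcal D$ of hyperelliptic jacobians. If
$\gamma\in Sp_3(\Q)$, an integer multiple of $\gamma$ defines isogenies
$A_x\to A_{\gamma x}$ for $x\in\h_3$. Pushing $C-C^-$ forward along these, we
get an algebraic normal function of infinite order that changes sign around
$\gamma\mathcal D$. Since $Sp_3(\Q)$ is dense in $Sp_3(\R)$, we can choose
$\gamma$ so that $\gamma\mathcal D$ meets $\Ut$. This is a contradiction.
\end{proof}

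We close with the promised proof of the main theorem of \cite{egs} on very
general abelian varieties. The original proof uses degenerations in many
parameters and the theory of regular matroids.

\begin{corollary}[Engel--de Gaay Fortman--Schreieder]
If $g\ge4$ and $1\le d\le g-2$, no odd multiple of $\omega_d$ is algebraic on
a very general principally polarized abelian variety of dimension $g$.
\end{corollary}

\begin{proof}
Otherwise there is a flat family of cycles $Z_s$ of class $m\omega_d$, with
$m$ odd, over a covering $S$ of a Zariski open subset of $\A_g(3)$. By
(\ref{zero}), $\nu(Z_s-Z_s^-)$ vanishes identically. Let $\overline S$ be the
normalization of $\A_g(3)$ in $S$. Choose a map from a smooth connected curve
$B$ to $\overline S$ whose image meets $S$ and which takes some point $b$ to
a point lying over a very general jacobian. The family of cycles extends, by
taking closures, to a flat family over $B$. Its fiber $Z_b$ has class
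$m\omega_d$, and $\nu(Z_b-Z_b^-)=0$ by continuity. This contradicts
(\ref{odd}).
\end{proof}

\end{document}
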